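\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\DeclareMathOperator{\adj}{adj}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\Hloc}{H^\infty_{\rm loc}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}

\begin{document}

\title[The focusing scattering transform on $L^2$]{Graphs of Hankel operators and the focusing scattering transform on $L^2(\bbR)$}
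\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the scattering transform of the focusing Zakharov--Shabat system is a bijection between $L^2(\bbR)$ and an explicit set of scattering data. No further decay and no genericity of the potential are assumed. As an application, we linearise the focusing cubic Schr\"odinger equation on all of $L^2(\bbR)$ and describe the weak limits of its solutions at large times.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec.a}

\subsection{The scattering transform}
Let $H^p$ denote the Hardy class in the upper half-plane $\bbC_+$, and let $e_1,e_2$ be the standard basis of $\bbC^2$. The focusing Zakharov--Shabat system with a complex potential $q\in L^2(\bbR)$ is
\begin{equation}
\partial_xw=(-izJ+Q)w,\qquad
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
Q=\begin{pmatrix}0&q\\-\overline q&0\end{pmatrix}.
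\label{a1}
\end{equation}
For $z\in\bbC_+$, its \emph{Jost solutions} are fixed by the conditions
$$
\lim_{x\to-\infty}e^{izx}\varphi(x,z)=e_1,\qquad
\lim_{x\to+\infty}e^{-izx}\psi(x,z)=e_2 .
$$
We write $\varphi(z)$, $\psi(z)$ for their values at $x=0$. As we shall see, these columns have entries in $H^\infty$, and so we can set
\begin{equation}
a=\det(\varphi,\psi)\ \text{ in }\bbC_+,\qquad
b=\jap{\varphi,\psi},\quad r=b/a\ \text{ a.e. on }\bbR.
\label{a2}
\end{equation}
The zeros $z_j$ of $a$ are the eigenvalues of \eqref{a1} in $\bbC_+$, and $\varphi(z_j)=\gamma_j\psi(z_j)$ with some $\gamma_j\neq0$. The classical scattering data consist of the reflection coefficient $r$, the eigenvalues $z_j$ and the norming constants $\gamma_j$.

Our subject is the inverse problem in $L^2(\bbR)$: which data occur, and what is needed to determine $q$? In this class $a$ may vanish on the real line, it may have infinitely many zeros, and it may have a singular inner factor. This factor is invisible in the classical data, and it carries norming constants of its own. The next definition treats all norming constants at once.

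Let $\theta$ be an inner function. We say that $u\in H^\infty$ is \emph{coprime} to $\theta$ if no non-constant inner function divides both. Let $G(\theta)$ be the multiplicative group of formal fractions $u/v$, where $u,v\in H^\infty$ are coprime to $\theta$, with the identification
$$
u/v=u'/v'\quad\Longleftrightarrow\quad uv'-u'v\in\theta H^\infty .
$$
For $\gamma=u/v\in G(\theta)$, we write
\begin{equation}
\varphi\equiv\gamma\psi \pmod\theta
\label{a3}
\end{equation}
if $\theta$ divides both entries of $v\varphi-u\psi$. This does not depend on the choice of $u,v$.

We call a triple $(r,\theta,\gamma)$ \emph{admissible} if $r$ is a measurable function on $\bbR$,
\begin{equation}
\theta(z)=\prod_j\frac{z-z_j}{z-\overline{z_j}}\,
\exp\Bigl(-i\int_\bbR\frac{d\sigma(s)}{z-s}\Bigr)
\label{a4}
\end{equation}
with $z_j\in\bbC_+$ and a singular measure $\sigma\geq0$, $\gamma$ is any element of $G(\theta)$, and
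\begin{equation}
\int_\bbR\log(1+\abs{r}^2)\,ds<\infty,\qquad
\sum_j\Im z_j<\infty,\qquad \sigma(\bbR)<\infty.
\label{a5}
\end{equation}
With $r$ we associate the outer function
$$
a_0(z)=\exp\Bigl(\frac1{2\pi i}\int_\bbR\frac{\log(1+\abs{r(s)}^2)}{z-s}\,ds\Bigr).
$$

\begin{theorem}\label{thm.a1}
\begin{enumerate}[\rm (i)]
\item
For every $q\in L^2(\bbR)$ there is a unique admissible triple $(r,\theta,\gamma)$, the \emph{scattering data} of $q$, such that $r=b/a$, $a=\theta a_0$ and \eqref{a3} holds. Moreover,
\begin{equation}
\norm{q}^2=\frac1\pi\int_\bbR\log(1+\abs{r}^2)\,ds+4\sum_j\Im z_j+2\sigma(\bbR).
\label{a6}
\end{equation}
\item
The scattering data determine $q$.
\item
Every admissible triple is the scattering data of some $q\in L^2(\bbR)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cr.a2}
Let $r$ and distinct points $z_j\in\bbC_+$ satisfy the first two conditions in \eqref{a5}, and let $\gamma_j$ be arbitrary non-zero numbers. Then infinitely many $q\in L^2(\bbR)$ have the classical data $(r,z_j,\gamma_j)$, with all zeros of $a$ simple. Exactly one of them has $\sigma=0$, and it is the one of least norm.
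\end{corollary}

The heart of Theorem~\ref{thm.a1} is part (iii), and the idea behind its proof comes from G\'erard and Pushnitski \cite{GP}. They consider an unbounded Hankel operator on its maximal domain, regard its graph as a shift-invariant subspace, and use the resulting parametrisation of the graph by \emph{bounded} analytic functions \cite{Timotin} to show that the minimal and maximal domains agree. We apply this to the Hankel operator with the symbol $r$, which is the operator of the Marchenko equation. Here $r$ need not be locally integrable, and the graph has to be modified by a congruence that encodes $\theta$ and $\gamma$. The four bounded functions which parametrise it turn out to be the entries of $\varphi$ and $\psi$.

\subsection{Discussion}
The transform goes back to \cite{ZS,AKNS}. Beals and Coifman \cite{BC} inverted it for generic integrable potentials, for which $a$ has finitely many zeros, none of them real. Zhou \cite{Zhou1,Zhou2} removed the genericity assumption in the Schwartz class and in weighted Sobolev spaces, by replacing the discrete data with a jump matrix on an auxiliary contour. Koch and Tataru \cite{KT} add and remove finitely many eigenvalues in unweighted Sobolev spaces. Special potentials with infinitely many eigenvalues were constructed in \cite{Kamvissis}, and an essential singularity of the type $e^{-i/z}$ appears in the rogue waves of infinite order \cite{BLM}.

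The square summable theory has mostly been developed for the discrete analogue of \eqref{a1}, under the name of nonlinear Fourier analysis. In the defocusing case the transform on $\ell^2(\bbZ)$ is onto but not injective, and the obstruction is a gap between a minimal and a maximal Hardy space; see Volberg and Yuditskii \cite{VY} and Tao and Thiele \cite{TT}. In the focusing case, Tsai \cite{Tsai} solved the half-line problem and studied rational and reflectionless data on the line. The closest result to ours that we know is due to Alexis, Lin, Mnatsakanyan, Thiele and Wang \cite{ALMTW}, following \cite{AMT}. They invert the transform on $\ell^2(\bbZ)$ when $a$ is \emph{outer}, also by means of an unbounded operator of Hankel type. This is the discrete counterpart of the case $\theta=1$. In Appendix~A we remove their assumption.

To our knowledge, neither the range of the focusing transform on $L^2(\bbR)$ nor a complete set of data for it was known. By Theorem~\ref{thm.a1}, there is no compatibility condition between $r$ and $(\theta,\gamma)$, and no growth condition on the norming constants. The potentials with a given pair $(a,b)$ are parametrised by $G(\theta)$, so this pair determines $q$ if and only if $a$ is outer. There are also non-zero potentials with $r=0$ and no eigenvalues.

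Some other tools are borrowed. Fractions with denominators coprime to $\theta$ form Sarason's local Smirnov class \cite{Sarason}. Deriving a factorisation from the Beurling--Lax theorem is standard for loop groups \cite{PS}. Our half-line result, Theorem~\ref{thm.c3}, is a continuous version of Tsai's theorem. Uniqueness on the half-line and the treatment of rational data are familiar from Weyl theory \cite{SSR}, but we include proofs.

\subsection{The flow of the cubic Schr\"odinger equation}
To every real polynomial $P$ corresponds an equation of the focusing hierarchy \cite{AKNS}. It is the compatibility condition of \eqref{a1} with a system
\begin{equation}
\partial_tw=(-iP(z)J+V)w .
\label{a7}
\end{equation}
Here $V$ is a polynomial in $z$, traceless and skew-Hermitian for real $z$. Its coefficients are polynomials without constant term in $q$, $\overline q$ and their $x$-derivatives. The choice $P=2z^2$ gives
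\begin{equation}
i\partial_tq+\partial_x^2q+2\abs{q}^2q=0,
\label{a8}
\end{equation}
which is globally well-posed in $L^2(\bbR)$ by a theorem of Tsutsumi \cite{Tsutsumi}.

Let $\calE$ be the space of entire functions that are real on $\bbR$, with locally uniform convergence. For $p\in\calE$, the function $e^{2ip}$ defines an element $[e^{2ip}]$ of $G(\theta)$, see Lemma~\ref{lma.d2}. Using Theorem~\ref{thm.a1}, we define $\Phi(p)q$ as the potential with the scattering data
$$
(e^{2ip}r,\ \theta,\ [e^{2ip}]\gamma).
$$

\begin{theorem}\label{thm.a3}
\begin{enumerate}[\rm (i)]
\item
$\Phi(p_1)\Phi(p_2)=\Phi(p_1+p_2)$ and $\norm{\Phi(p)q}=\norm{q}$.
\item
The map $(p,q)\mapsto\Phi(p)q$ is continuous from $\calE\times L^2(\bbR)$ to $L^2(\bbR)$.
\item
Every Schwartz class solution of the equation corresponding to $P$ satisfies $q(t)=\Phi(tP)q(0)$.
\item
For every $q(0)\in L^2(\bbR)$, the solution of \eqref{a8} is $q(t)=\Phi(2tz^2)q(0)$.
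\end{enumerate}
\end{theorem}

In particular, the Schwartz solutions of any equation of the hierarchy are orbits of a continuous group on $L^2(\bbR)$. For \eqref{a8} and the modified KdV equation, such an extension is known even below $L^2$ \cite{HKV}. For higher equations see \cite{Adams}, where the regularity required grows with the order, and for the KdV hierarchy see \cite{KKL}. As in \cite{GP}, we obtain (ii) from weak convergence and conservation of the norm.

Our last result shows that the singular factor of $\theta$ disperses, as radiation does.

\begin{theorem}\label{thm.a4}
Let $q(t)$ be the solution of \eqref{a8} with $q(0)\in L^2(\bbR)$, and let $\abs{t_n}\to\infty$.
\begin{enumerate}[\rm (i)]
\item
Suppose that $x_n\in\bbR$ and $q(t_n,\cdot+x_n)\to q_*$ weakly in $L^2(\bbR)$. Then the coefficient $a_*$ of $q_*$ is a Blaschke product (possibly equal to $1$). Its zeros are simple, are zeros of $a$, and all have the same real part.
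\item
Every zero of $a$ is a zero of $a_*$ for a suitable subsequence and suitable $x_n$.
\end{enumerate}
\end{theorem}

Thus every non-zero weak limit is a bound state of solitons with a common velocity, and all weak limits vanish if and only if $q(0)$ has no eigenvalues. The theorem gives no rate and does not describe the radiation in norm. For generic data in a weighted space, much finer asymptotics are in \cite{BJM}. For recent results on soliton resolution for equations with a Lax pair on a Hardy space, see \cite{GG,PT}.

\subsection{The structure of the paper}
Section~\ref{sec.b} constructs $\varphi$ and $\psi$ from the scattering data. Section~\ref{sec.c} recovers $q$ from $\varphi$ and $\psi$ and completes the proof of Theorem~\ref{thm.a1}. Theorems~\ref{thm.a3} and \ref{thm.a4} are proved in Sections~\ref{sec.d} and \ref{sec.e}.

\subsection{Notation}
The inner product of $\bbC^2$, linear in the first argument, is $\jap{\cdot,\cdot}$, and $\abs{\cdot}$ is its norm. We write $\norm{\cdot}$ for the $L^2$ norm of a potential and for the operator norm of a matrix. If a $2\times2$ matrix $A$ has determinant $1$, then $\norm{A^{-1}}=\norm{A}$. We set $\zeta(z)=(z-i)/(z+i)$. Standard facts on Hardy classes \cite{Garnett} are used freely. Among them is Smirnov's theorem: the quotient of an $H^2$ function by a bounded outer function is in $H^p$ as soon as its boundary values are in $L^p$.

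\section{The graph of the Hankel operator}\label{sec.b}

\subsection{Primitive columns}
A column $\chi=(\chi_1,\chi_2)^\top$ with entries in $H^\infty$ is \emph{inner} if $\abs{\chi}=1$ a.e. on $\bbR$. It is \emph{primitive} if, in addition, no non-constant inner function divides both entries. Recall that if $v$ is coprime to $\theta$ and $\theta$ divides $vf$, then $\theta$ divides $f$.

\begin{lemma}\label{lma.b1}
Let $\theta$ be an inner function.
\begin{enumerate}[\rm (i)]
\item
If $\chi$ is primitive, then $\chi_1+c\chi_2$ is coprime to $\theta$ for all but countably many $c\in\bbC$.
\item
If $\varphi,\psi$ are primitive and $\theta$ divides $a=\det(\varphi,\psi)$, then exactly one $\gamma\in G(\theta)$ satisfies \eqref{a3}.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\omega_c$ be the greatest common inner divisor of $\theta$ and $\chi_1+c\chi_2$. As $\chi$ is primitive, the functions $\omega_c$ are pairwise coprime, so every finite product of distinct ones divides $\theta$. At a point $z$ with $\theta(z)\neq0$ we get $\sum_c\log(1/\abs{\omega_c(z)})<\infty$. Hence all but countably many $\omega_c$ are constant.

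(ii) Choose $c$ such that $u=\varphi_1+c\varphi_2$ and $v=\psi_1+c\psi_2$ are coprime to $\theta$. Then
\begin{equation}
v\varphi-u\psi=a\,(c,-1)^\top,
\label{b1}
\end{equation}
so $\gamma=u/v$ satisfies \eqref{a3}. If $\theta$ divides $v'\varphi-u'\psi$, then multiplying by the row $(1,c)$ we see that it divides $v'u-u'v$.
\end{proof}

The goal of this section is the following factorisation theorem.

\begin{theorem}\label{thm.b2}
Let $a\in H^\infty$, $a\not\equiv0$, and $b\in L^\infty(\bbR)$ satisfy $\abs{a}^2+\abs{b}^2=1$ a.e. Write $a=\theta a_0$ with $\theta$ inner and $a_0$ outer, and let $\gamma\in G(\theta)$. Then there are primitive columns $\varphi,\psi$ such that
\begin{equation}
\det(\varphi,\psi)=a,\qquad \jap{\varphi,\psi}=b,\qquad \varphi\equiv\gamma\psi\pmod\theta .
\label{b2}
\end{equation}
They are unique up to $(\varphi,\psi)\mapsto(C\varphi,C\psi)$ with a constant $C\in SU(2)$.
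\end{theorem}

\subsection{The invariant subspace}
Write $\gamma=u/v$ and define
$$
Y=\{(f,k)\in H^2\oplus L^2(\bbR):\ g:=ak-bf\in H^2,\quad uf+vg\in\theta H^2\}.
$$
If $\theta=1$ and $r=b/a\in L^2(\bbR)$, the conditions say that $k$ and $rf$ have the same anti-analytic part. In this case $Y$ is the sum of $\{0\}\oplus H^2$ and the graph of the maximal Hankel operator with the symbol $r$.

In general, $Y$ is a closed subspace of $L^2(\bbR;\bbC^2)$ and $\zeta Y\subset Y$. If $(f,k)\in\bigcap_n\zeta^nY$, then $f=g=0$, and so $k=0$. We can therefore apply the following form of the Beurling--Lax--Halmos theorem.

\begin{theorem}[{see \cite[Lecture VI]{Helson}}]\label{thm.b3}
Let $Y\subset L^2(\bbR;\bbC^2)$ be a closed subspace with $\zeta Y\subset Y$ and $\bigcap_{n\geq0}\zeta^nY=\{0\}$. Then $Y=UH^2(\bbC^d)$, where $d\leq2$ and $U$ is a measurable $2\times d$ matrix function, isometric a.e. It is unique up to a constant unitary factor on the right.
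\end{theorem}

We need a little algebra. For any two columns $\varphi,\psi$, set
\begin{equation}
K=\begin{pmatrix}1&0\\-b&a\end{pmatrix},\qquad
N=\begin{pmatrix}\psi_2&-\psi_1\\-\varphi_2&\varphi_1\end{pmatrix}.
\label{b3}
\end{equation}
Thus $K$ maps $(f,k)$ to $(f,g)$, and $\det N=\det(\varphi,\psi)$. On the real line,
\begin{equation}
NN^*=KK^*\quad\Longleftrightarrow\quad
\abs{\varphi}=\abs{\psi}=1\ \text{ and }\ \jap{\varphi,\psi}=b .
\label{b4}
\end{equation}
If $(f,g)^\top=Nh$, then $f=\det(h,\psi)$, $g=\det(\varphi,h)$, and
\begin{equation}
f\varphi+g\psi=\det(\varphi,\psi)\,h,\qquad uf+vg=\det(v\varphi-u\psi,h).
\label{b5}
\end{equation}

\subsection{Proof of Theorem~\ref{thm.b2}: existence}
The role played in \cite{GP} by polynomials is played here by three explicit elements of $Y$. Let
$$
y_1=(\theta,0)^\top,\qquad y_2=(0,\theta)^\top,\qquad y_3=(v,-u)^\top .
$$
The matrix $a_0K^{-1}=\overline\theta\adj K$ is bounded on $\bbR$, and therefore
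\begin{equation}
(z+i)^{-1}a_0K^{-1}y_j\in Y,\qquad j=1,2,3.
\label{b6}
\end{equation}
The first two of these vectors are linearly independent at almost every point. So $d=2$ in Theorem~\ref{thm.b3}, and $U$ is unitary a.e.

The bounded matrix $KU$ maps $H^2(\bbC^2)$ into itself, so its entries are in $H^\infty$. We define $\varphi,\psi$ by \eqref{b3} with $N=KU$. By \eqref{b4}, these are inner columns with $\jap{\varphi,\psi}=b$. By the definition of $Y$ and \eqref{b5}, we have $\det(v\varphi-u\psi,h)\in\theta H^2$ for all $h\in H^2(\bbC^2)$. This gives \eqref{a3}.

Since $\abs{\det N}=\abs{a}$ on $\bbR$, we have $\det N=\theta'a_0$ with $\theta'$ inner. The function $v\det N=\det(v\varphi-u\psi,\psi)$ is divisible by $\theta$, so $\theta$ divides $\theta'$.

For the converse, write the vectors \eqref{b6} as $(z+i)^{-1}Uh_j$. Then $(z+i)^{-1}h_j\in H^2(\bbC^2)$ and $h_j$ is bounded on $\bbR$. Hence
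\begin{equation}
Nh_j=a_0y_j,\qquad h_j\in H^\infty(\bbC^2).
\label{b7}
\end{equation}
Taking the determinants of the pairs with indices $(1,2)$ and $(3,2)$, we find that $\theta'$ divides $\theta^2$ and $\theta v$. So $\theta'/\theta$ divides both $\theta$ and $v$, and is constant. After multiplying $U$ by a unimodular constant, we obtain $\det(\varphi,\psi)=a$.

Finally, by \eqref{b7}, a common inner divisor of $\psi_1,\psi_2$ divides $\theta$ and $v$, and a common inner divisor of $\varphi_1,\varphi_2$ divides $\theta$ and $u$. Thus both columns are primitive.

\subsection{Proof of Theorem~\ref{thm.b2}: uniqueness}
Let $\varphi,\psi$ be inner columns satisfying \eqref{b2}, and put $U=K^{-1}N$. By \eqref{b4}, $U\in SU(2)$ a.e., and by \eqref{b5}, $UH^2(\bbC^2)\subset Y$. Conversely, let $(f,k)\in Y$ and
$$
h=U^{-1}(f,k)^\top=(f\varphi+g\psi)/a\in L^2(\bbR;\bbC^2).
$$
The identity
$$
v(f\varphi+g\psi)=f(v\varphi-u\psi)+(uf+vg)\psi
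$$
shows that $\theta$ divides $f\varphi+g\psi$. By Smirnov's theorem, $h\in H^2(\bbC^2)$. So $Y=UH^2(\bbC^2)$. By Theorem~\ref{thm.b3}, $U$ and $N$ are unique up to a constant right factor, which lies in $SU(2)$. As $(\varphi,\psi)=\adj N$, the theorem follows. \qed

\section{Recovering the potential}\label{sec.c}

\subsection{Behaviour at infinity}
Let $\calB$ be the set of all $f$ in the closed unit ball of $H^\infty$ with $1-f(iy)=O(1/y)$ as $y\to+\infty$. The next two lemmas are classical facts on angular derivatives.

\begin{lemma}\label{lma.c1}
The class $\calB$ consists of the functions
\begin{equation}
f(z)=\prod_j\frac{z-z_j}{z-\overline{z_j}}\,\exp\Bigl(-i\int_\bbR\frac{d\nu(s)}{z-s}\Bigr)
\label{c1}
\end{equation}
with $\nu\geq0$ and $m(f):=2\sum_j\Im z_j+\nu(\bbR)<\infty$. For such $f$ we have $y(1-f(iy))\to m(f)$ as $y\to\infty$, and
\begin{equation}
\int_\bbR\log\frac1{\abs{f(x+iy)}}\,dx\leq\pi m(f),\qquad y>0.
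\label{c2}
\end{equation}
\end{lemma}
\begin{proof}
If $f$ is given by \eqref{c1}, the limit follows by dominated convergence, since $\abs{iy-\overline{z_j}}\geq y$ and $\abs{iy-s}\geq y$. Conversely, for $f\in\calB$ the canonical factorisation gives
$$
\log\frac1{\abs{f(z)}}=\tau\Im z+\sum_j\log\Bigl|\frac{z-\overline{z_j}}{z-z_j}\Bigr|
+\int_\bbR\frac{\Im z}{\abs{z-s}^2}\,d\nu(s)
$$
with $\tau\geq0$, $\nu\geq0$. Put $z=iy$, multiply by $y$ and let $y\to\infty$. By Fatou's lemma, $\tau=0$ and $m(f)<\infty$. So \eqref{c1} holds up to a unimodular constant, which equals $1$ because $f(iy)\to1$. The integral in \eqref{c2} equals $2\pi\sum_j\min(y,\Im z_j)+\pi\nu(\bbR)$.
\end{proof}

In particular, every inner divisor of a function in $\calB$ belongs to $\calB$ up to a unimodular constant, and is coprime to $e^{i\tau z}$ for all $\tau>0$.

\begin{lemma}\label{lma.c2}
Let $\chi$ be an inner column with $1-\abs{\chi(iy)}\leq\kappa/y$ for large $y$. Then there is a unit vector $e$ such that $\jap{\chi,e}\in\calB$, $\chi(iy)\to e$ as $y\to\infty$, and
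\begin{equation}
\abs{1-\jap{\chi(z),e}}^2\leq\frac{\kappa}{2\Im z}\bigl(1-\abs{\chi(z)}^2\bigr),\qquad z\in\bbC_+ .
\label{c3}
\end{equation}
\end{lemma}
\begin{proof}
Positivity of the Pick kernel of the contractive row $\chi^\top$ gives
$$
\frac{\abs{1-\jap{\chi(z),\chi(iy)}}^2}{\abs{z+iy}^2}
\leq\frac{1-\abs{\chi(z)}^2}{2\Im z}\cdot\frac{1-\abs{\chi(iy)}^2}{2y}.
$$
Letting $y\to\infty$ along a sequence on which $\chi(iy)$ has a limit $e$, we get \eqref{c3}. Since $1-\abs{\chi}^2\leq2\abs{1-\jap{\chi,e}}$, it follows that $\abs{1-\jap{\chi(z),e}}\leq\kappa/\Im z$. This implies the other claims.
\end{proof}

\subsection{Jost solutions}\label{sec.c2}
Let $W(x,z)$ be the fundamental matrix of \eqref{a1} with $W(0,z)=I$. It is entire in $z$, and since $Q$ is traceless and skew-Hermitian,
\begin{equation}
\det W=1,\qquad W(x,\overline z)^*=W(x,z)^{-1},\qquad \norm{W(x,z)}\leq e^{\abs{x\Im z}}.
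\label{c4}
\end{equation}
For $z\in\bbC_+$, write $e^{-izx}\psi(x,z)=(\beta,\alpha)^\top$. Then \eqref{a1} becomes
\begin{equation}
\partial_x\beta=-2iz\beta+q\alpha,\qquad \partial_x\alpha=-\overline q\beta,
\label{c5}
\end{equation}
and we solve it in the integral form
$$
\beta(x)=-\int_x^\infty e^{2iz(s-x)}q(s)\alpha(s)\,ds,\qquad
\alpha(x)=1+\int_x^\infty\overline{q(s)}\beta(s)\,ds .
$$
By Young's inequality, this is a contraction for $\alpha\in L^\infty(x_0,\infty)$ once $\int_{x_0}^\infty\abs{q}^2<2\Im z$. The solution extends to all $x$ by \eqref{c5}. It is holomorphic in $z$ and continuous in $q\in L^2$. Any solution $w$ of \eqref{a1} which is bounded as $x\to+\infty$ is a multiple of $\psi$, because the constant $\det(w,\psi)$ tends to zero.

From \eqref{c5} we get $\partial_x(\abs{\alpha}^2+\abs{\beta}^2)=4\abs{\beta}^2\Im z\geq0$. Hence
\begin{equation}
\abs{e^{-izx}\psi(x,z)}\leq1,\qquad
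\abs{1-\alpha(x,z)}\leq\frac1{2\Im z}\int_x^\infty\abs{q}^2ds.
\label{c6}
\end{equation}
For $z=iy$ with $y\to\infty$, it follows that $\alpha\to1$ uniformly in $x$ and $2y\beta\to-q$ in $L^2$. Also $\abs{\beta(0,iy)}\leq\int_0^\infty e^{-2ys}\abs{q}\,ds$. Therefore, at $x=0$,
\begin{equation}
\psi_2\in\calB,\qquad m(\psi_2)=\frac12\int_0^\infty\abs{q}^2dx,\qquad \psi_1(iy)=o(y^{-1/2}).
\label{c7}
\end{equation}

The column $\psi(z)$ depends only on the restriction of $q$ to $\bbR_+$. The column $(\varphi_2,\varphi_1)^\top(-x,z)$ is the solution $\psi$ for the potential $\overline{q(-x)}$. So every statement about $\psi$ has a mirror image for $\varphi$, which we use without further comment.

\begin{theorem}\label{thm.c3}
Let $\calP$ be the set of primitive columns $\chi$ with $\chi_2\in\calB$. The map $q\mapsto\psi$ is a bijection from $L^2(\bbR_+)$ onto $\calP$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm.c3}: $\psi$ is primitive}
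Put $\Psi_x(z)=e^{-izx}W(x,z)\psi(z)$ for $x>0$. This column is bounded by $1$ in $\bbC_+$, and $\abs{\Psi_x(i)}\to1$ as $x\to\infty$. By \eqref{c4}, $\abs{\Psi_x}=\abs{\psi}$ a.e. on $\bbR$, and so
$$
\abs{\Psi_x(i)}\leq\frac1\pi\int_\bbR\frac{\abs{\psi(s)}}{1+s^2}\,ds\leq1 .
$$
Thus $\psi$ is inner. Let an inner function $\omega$ divide both entries of $\psi$. As $e^{izx}W(x,z)$ is bounded in $\bbC_+$, $\omega$ divides $e^{2izx}\Psi_x$. Since $\omega$ divides $\psi_2\in\calB$, it is coprime to $e^{2izx}$, and so it divides $\Psi_x$. Hence $\abs{\omega(i)}\geq\abs{\Psi_x(i)}\to1$, and $\omega$ is constant.

\subsection{Proof of Theorem~\ref{thm.c3}: injectivity}
Let two potentials $q_1,q_2$, extended by zero to $\bbR_-$, have the same column $\psi(z)$. For both of them $\varphi(z)=e_1$. Fix $x>0$ and set
$$
M_j(z)=W_j(x,z)\,(e_1,\psi(z))\,e^{izxJ},\qquad
R(z)=W_1(x,z)W_2(x,z)^{-1}.
$$
Then $R$ is entire and $RM_2=M_1$. By \eqref{c6} and its mirror image, the matrices $M_j$ are bounded in $\bbC_+$, $M_j(iy)\to I$, and $\abs{\det M_j}=\abs{\psi_2}\geq1/2$ for $\Im z>\norm{q_1}^2$. So $R$ is bounded in this half-plane. By \eqref{c4}, $R$ is bounded in horizontal strips and $\norm{R(\overline z)}=\norm{R(z)}$. Liouville's theorem gives $R=I$. As $x$ is arbitrary, $q_1=q_2$.

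\subsection{Weak limits and rational columns}

\begin{lemma}\label{lma.c4}
Let $q_n\to q$ weakly in $L^2$. Then $W_n(x,z)\to W(x,z)$ for all $x,z$. Suppose that holomorphic columns $\chi^{(n)}$ converge to $\chi$ locally uniformly in $\bbC_+$, and
\begin{equation}
\abs{e^{-izx}W_n(x,z)\chi^{(n)}(z)}\leq1,\qquad x\geq0,\quad z\in\bbC_+.
\label{c8}
\end{equation}
Then $\chi=\omega\psi$, where $\psi$ is the column of $q$ and $\omega$ is in the unit ball of $H^\infty$. If $\chi\in\calP$, then $\chi=\psi$.
\end{lemma}
\begin{proof}
On compact intervals the functions $W_n(\cdot,z)$ are uniformly bounded and their derivatives are bounded in $L^2$. Every uniform limit point solves the integral form of \eqref{a1} with the potential $q$, so $W_n\to W$. Thus $\abs{e^{-izx}W(x,z)\chi(z)}\leq1$ for $x\geq0$. By Section~\ref{sec.c2}, $\chi(z)=\omega(z)\psi(z)$, and letting $x\to\infty$ gives $\abs{\omega}\leq1$. As $\psi(z)\neq0$, the function $\omega$ is holomorphic. If $\chi\in\calP$, then $\omega$ is inner because both columns are inner, and constant because $\chi$ is primitive. Its value at $i\infty$ is $1$.
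\end{proof}

\begin{lemma}\label{lma.c5}
Let $\chi$ be a rational inner column with $\chi(\infty)=e_2$. Then there is a smooth potential $q$ such that, for every $x$, $e^{-izx}W(x,z)\chi(z)$ is a rational inner column equal to $e_2$ at infinity. Moreover, $\int_0^\infty\abs{q}^2\leq2m(\chi_2)$.
\end{lemma}
\begin{proof}
We use the classical Darboux transformation and induction on the total order of the poles of $\chi$. If there are none, take $q=0$. Otherwise let $\overline\lambda$ be a pole, $\eta=\Im\lambda>0$, and let $w_0$ be the leading Laurent coefficient there. The identity $\jap{\chi(z),\chi(\overline z)}=1$ gives $\chi(\lambda)\perp w_0$. For a rank one orthogonal projection $\Pi$, put
$$
B_\Pi(z)=I-\Pi+\frac{z-\lambda}{z-\overline\lambda}\,\Pi .
$$
Let $\Pi_0$ be the projection onto $w_0$. Then $\chi^0=B_{\Pi_0}^{-1}\chi$ has no pole at $\lambda$, and the order of its pole at $\overline\lambda$ is lower. So the induction hypothesis provides a potential $Q^0$ for $\chi^0$.

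Let $w$ solve \eqref{a1} with the potential $Q^0$, $z=\lambda$ and $w(0)=w_0$, and let $\Pi(x)$ be the projection onto $w(x)$. The matrix $Q=Q^0+2\eta[J,\Pi]$ has the form required in \eqref{a1}. We claim that
\begin{equation}
\partial_xB_\Pi+B_\Pi(-izJ+Q^0)=(-izJ+Q)B_\Pi .
\label{c9}
\end{equation}
The difference of the two sides is rational in $z$, vanishes at infinity, and has at most a simple pole at $\overline\lambda$. With $A=-i\overline\lambda J+Q^0$, the residue is a multiple of
$$
\partial_x\Pi-[A,\Pi]-2\eta[J,\Pi]\Pi .
$$
This vanishes, because $\partial_xw=(A+2\eta J)w=-A^*w$ implies
$$
\partial_x\Pi=(I-\Pi)(A+2\eta J)\Pi-\Pi A(I-\Pi).
$$
By \eqref{c9}, $W\chi=B_{\Pi(x)}W^0\chi^0$, which completes the induction.

Now write $e^{-izx}W\chi=(\beta,\alpha)^\top$. At infinity, $\alpha=1-i\mu(x)/z+O(z^{-2})$, where $\mu(x)=m(\alpha(x,\cdot))\geq0$. The first equation in \eqref{c5} gives $\beta=q/(2iz)+O(z^{-2})$, and the second gives $\mu'=-\abs{q}^2/2$. So $\int_0^\infty\abs{q}^2\leq2\mu(0)$.
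\end{proof}

\subsection{Proof of Theorem~\ref{thm.c3}: surjectivity}
First we recall that any holomorphic map $f$ from $\bbC_+$ to the open unit ball of $\bbC^2$ is a locally uniform limit of rational inner columns with values in the open ball. Indeed, by the Schwarz lemma $f=T(\zeta f_1)$, where $T$ is an automorphism of the ball with $T(0)=f(i)$, and $\abs{f_1}\leq1$. Either $f_1$ is a constant unit vector, or we can repeat this step. If the process stops, $f$ is itself rational and inner. Otherwise, replacing $f_n$ by a constant unit vector produces a rational inner column with the same first $n$ Taylor coefficients at $i$ as $f$.

Let $\chi\in\calP$. If $\chi$ is constant, take $q=0$. Otherwise $\abs{\chi}<1$ in $\bbC_+$, and \eqref{c3} holds with $e=e_2$ and some $\kappa>0$. The Cayley map
$$
\calC(\beta,\alpha)=(g,h)=\Bigl(\frac{\beta}{1-\alpha},\ i\,\frac{1+\alpha}{1-\alpha}\Bigr),
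\qquad
\Im h-\abs{g}^2=\frac{1-\abs{\alpha}^2-\abs{\beta}^2}{\abs{1-\alpha}^2},
$$
takes the ball biholomorphically onto $\{\Im h>\abs{g}^2\}$. By \eqref{c3}, the function $\calC\chi-(0,z/\kappa)$ still takes values in this domain, so it equals $\calC f$ with $f$ as above. Approximate $f$ by rational inner columns $f^{(n)}$ and set
$$
\chi^{(n)}=\calC^{-1}\bigl(\calC f^{(n)}+(0,z/\kappa)\bigr).
$$
These are rational inner columns converging to $\chi$. Since $1-\alpha=2i/(h+i)$, they satisfy $\abs{1-\chi^{(n)}_2(z)}\leq2\kappa/\Im z$. Lemma~\ref{lma.c5} gives potentials $q_n$ on $\bbR_+$ with $\norm{q_n}^2\leq4\kappa$ which satisfy \eqref{c8}. By Lemma~\ref{lma.c4}, any weak limit point of $q_n$ has $\psi=\chi$. \qed

\subsection{Proof of Theorem~\ref{thm.a1}}
(i) By Theorem~\ref{thm.c3}, the columns $\varphi,\psi$ are primitive. So $\abs{a}\leq1$ in $\bbC_+$, and $\abs{a}^2+\abs{b}^2=1$ on $\bbR$. By \eqref{c7} and its mirror image, $a=\varphi_1\psi_2-\varphi_2\psi_1$ belongs to $\calB$ and
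\begin{equation}
2m(a)=\norm{q}^2 .
\label{c10}
\end{equation}
In the representation \eqref{c1} of $a$, the absolutely continuous part of $\nu$ has the density $-\frac1\pi\log\abs{a}=\frac1{2\pi}\log(1+\abs{r}^2)$. This gives $a=\theta a_0$, \eqref{a5} and \eqref{a6}. Lemma~\ref{lma.b1} provides $\gamma$.

(ii) The data determine $a$ and $b$. By Theorem~\ref{thm.b2} they determine the matrix $(\varphi,\psi)$ up to a constant left factor, and this factor is fixed by $(\varphi,\psi)(iy)\to I$. By Theorem~\ref{thm.c3}, $\varphi$ and $\psi$ determine $q$ on $\bbR_-$ and on $\bbR_+$.

(iii) Given an admissible triple, put $a=\theta a_0\in\calB$ and $b=ra$, and take $\varphi,\psi$ from Theorem~\ref{thm.b2}. Since $\abs{a}\leq\abs{\varphi}\abs{\psi}$, both $1-\abs{\varphi(iy)}$ and $1-\abs{\psi(iy)}$ are $O(1/y)$. By Lemma~\ref{lma.c2}, the two columns tend to unit vectors $e'$, $e''$ at $i\infty$. As $\det(e',e'')=1$, the matrix $(e',e'')$ is in $SU(2)$. Multiplying by its inverse, we may assume that $e'=e_1$ and $e''=e_2$. Then $\varphi_1,\psi_2\in\calB$, and Theorem~\ref{thm.c3} gives potentials on $\bbR_-$ and $\bbR_+$ with these columns. By \eqref{b2}, together they form a potential with the prescribed data. \qed

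\subsection{Proof of Corollary~\ref{cr.a2}}
Take any finite singular measure $\sigma\geq0$. In \eqref{a4}, let $\theta_0$ be the singular factor and $\theta_j$, $j\geq1$, the Blaschke factors. Put $\gamma_0=1$ and
\begin{equation}
u=\sum_{j\geq0}\eps_j\gamma_j\,\theta/\theta_j,\qquad v=\sum_{j\geq0}\eps_j\,\theta/\theta_j,
\label{c11}
\end{equation}
where $\eps_j>0$ and $\sum_j\eps_j(1+\abs{\gamma_j})<\infty$. Modulo $\theta_j$ only the $j$th terms survive. So $u$ and $v$ are coprime to each $\theta_j$, hence to $\theta$, and $u(z_j)=\gamma_jv(z_j)$. Thus every $\sigma$ yields a potential with the given classical data. If $\sigma=0$, an element of $G(\theta)$ is determined by its values at the points $z_j$. The claim about the norm follows from \eqref{a6}. \qed

\section{The flows}\label{sec.d}

\subsection{Entire functions modulo $\theta$}
Let $\Hloc$ be the algebra of holomorphic functions in $\bbC_+$ which are bounded on every bounded subset of $\bbC_+$.

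\begin{lemma}\label{lma.d1}
Let $f\in\calB$, and let $D$ be the open disk of radius $\rho$ centred at $z_0\in\bbC_+$. Let $h$ be a bounded holomorphic scalar or matrix function in $D\cap\bbC_+$. Suppose that $\norm{fh}\leq C$ in $D\cap\bbC_+$ and $\norm{h}\leq C$ a.e. on $D\cap\bbR$. Then $\norm{h(z_0)}\leq Ce^{2m(f)/\rho}$.
\end{lemma}
\begin{proof}
As $h$ is bounded, $\limsup\norm{h}\leq C$ at every point of $D\cap\bbR$. So $\log^+(\norm{h}/C)$, extended by zero, is subharmonic in $D$. In $D\cap\bbC_+$ it is at most $\log(1/\abs{f})$. By \eqref{c2}, its mean over $D$ is at most $2\rho\cdot\pi m(f)/(\pi\rho^2)$.
\end{proof}

Applying the lemma with $\rho=1$ at every point of $\bbC_+$, we find
\begin{equation}
H^\infty\cap\omega\Hloc=\omega H^\infty\qquad\text{for every inner }\omega\in\calB .
\label{d1}
\end{equation}

\begin{lemma}\label{lma.d2}
Let $\theta\in\calB$ be inner and let $F$ be an entire function without zeros.
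\begin{enumerate}[\rm (i)]
\item
Exactly one element $[F]\in G(\theta)$ has a representative $u/v$ with $u-Fv\in\theta\Hloc$. The map $F\mapsto[F]$ is multiplicative.
\item
Let $f,g,v\in H^\infty$, with $v$ coprime to $\theta$. If $v(f+Fg)\in\theta\Hloc$, then $f+Fg\in\theta\Hloc$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that the zeros and the singular measure of an inner function $\omega\in\calB$ lie in a bounded set. By \eqref{c1}, $\omega$ is holomorphic and non-zero near $\infty$. Let $F_\omega$ be the sum of the non-negative powers in the Laurent series of $F/\omega$ at $\infty$. Then
\begin{equation}
F=f_\omega+\omega F_\omega,\qquad f_\omega\in H^\infty,\quad F_\omega\text{ entire}.
\label{d2}
\end{equation}
Write $\theta=\prod_{j\geq0}\theta_j$, where $\theta_j\in\calB$ carries the zeros and the singular measure of $\theta$ in $\{j\leq\abs{z}<j+1\}$.

(i) Define $u,v$ by \eqref{c11} with these $\theta_j$ and with $f_{\theta_j}$ in place of $\gamma_j$. If $\eps_j$ decay fast enough, then $u,v\in H^\infty$ and the function $(u-Fv)/\theta=-\sum_j\eps_jF_{\theta_j}$ is entire. As before, $v$ is coprime to $\theta$. If $\omega\in\calB$ is a common inner divisor of $u$ and $\theta$, then $v\in\omega\Hloc$, because $1/F$ is entire. By \eqref{d1}, $\omega$ divides $v$, so it is constant. Thus $u/v\in G(\theta)$. For another such fraction $u'/v'$ we have $uv'-u'v\in\theta\Hloc$, and \eqref{d1} gives uniqueness. Multiplicativity follows from uniqueness.

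(ii) Use \eqref{d2} with $\omega=\theta_0\cdots\theta_n$. By \eqref{d1}, $\omega$ divides $v(f+f_\omega g)$, and hence $f+f_\omega g$. So $f+Fg\in\omega\Hloc$. It remains to note that $\omega/\theta$ is bounded for $\abs{z}\leq n$, and $n$ is arbitrary.
\end{proof}

Theorem~\ref{thm.a3}(i) follows from this lemma and \eqref{a6}.

\subsection{The action of $\Phi(p)$ on Jost solutions}

\begin{lemma}\label{lma.d3}
Let $q,\wt q\in L^2(\bbR)$ and $p\in\calE$. Then $\wt q=\Phi(p)q$ if and only if there is an entire matrix function $E$, with values in $SU(2)$ on $\bbR$, such that
\begin{equation}
\wt\varphi=e^{ip}E\varphi,\qquad \wt\psi=e^{-ip}E\psi .
\label{d3}
\end{equation}
In this case
\begin{equation}
\norm{E(z)}\leq2\exp\Bigl(\norm{q}^2+\max_{\abs{z'-z}\leq1}\abs{p(z')}\Bigr),\qquad z\in\bbC.
\label{d4}
\end{equation}
\end{lemma}
\begin{proof}
Let $\gamma=u/v$, and let $u_1/v_1$ be the representative of $[e^{2ip}]$ from Lemma~\ref{lma.d2}. In this proof, congruences are taken modulo $\theta\Hloc$.

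Assume \eqref{d3}. Then $\wt a=a$, $\wt b=e^{2ip}b$ and
$$
vv_1\wt\varphi-uu_1\wt\psi\equiv v_1e^{ip}E(v\varphi-u\psi)\equiv0 .
$$
By \eqref{d1}, this means that $\wt\gamma=[e^{2ip}]\gamma$.

Conversely, let $\wt q=\Phi(p)q$, so that $\wt a=a$. Define
\begin{equation}
E=(e^{-ip}\wt\varphi,\ e^{ip}\wt\psi)\,(\varphi,\psi)^{-1}.
\label{d5}
\end{equation}
This function is meromorphic in $\bbC_+$, with $\det E=1$ and $\norm{aE}\leq2e^{\abs{p}}$. On $\bbR$ the two pairs of columns in \eqref{d5} have the same Gram matrix, so $E\in SU(2)$ a.e. For $h\in\bbC^2$ and $(f,g)^\top=Nh$, we obtain from \eqref{b5}
$$
e^{ip}aEh=f\wt\varphi+e^{2ip}g\wt\psi,\qquad
vv_1\bigl(f\wt\varphi+e^{2ip}g\wt\psi\bigr)\equiv u_1(uf+vg)\wt\psi\equiv0 .
$$
By Lemma~\ref{lma.d2}(ii), the entries of $a_0E$ are in $\Hloc$.

Let $a_\eps$ be an outer function with the modulus $\max(\abs{a_0},\eps)$ on $\bbR$. Then $\abs{a_0/a_\eps}\leq1$ in $\bbC_+$, and $\abs{a_0/a_\eps}\to1$ pointwise as $\eps\to0$. Apply Lemma~\ref{lma.d1} to $a_0E/a_\eps$, with $f=a$ and $\rho=1$, and let $\eps\to0$. In view of \eqref{c10}, this gives \eqref{d4} in $\bbC_+$. Extend $E$ to the lower half-plane by $E(z)=\adj(E(\overline z)^*)$. The extension is locally bounded, and its boundary values from the two sides agree a.e. By Morera's theorem it is entire.
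\end{proof}

\subsection{Proof of Theorem~\ref{thm.a3}(ii)}
Let $q_n\to q$ in $L^2$, $p_n\to p$ in $\calE$, and $\wt q_n=\Phi(p_n)q_n$. Since $\norm{\wt q_n}\to\norm{\Phi(p)q}$, it suffices to show that every weak limit point $\wt q$ of $\wt q_n$ equals $\Phi(p)q$.

Let $E_n$ be the matrices of Lemma~\ref{lma.d3}. By \eqref{d4}, we can pass to a subsequence on which $\wt q_n\to\wt q$ weakly and $E_n\to E$ locally uniformly in $\bbC$. The Jost columns of $q_n$ converge to those of $q$. So the columns $\wt\psi^{(n)}$ of $\wt q_n$ converge to
$$
\chi=e^{-ip}E\psi .
$$
Let us check that $\chi\in\calP$. By \eqref{c6}, $\abs{\chi}\leq1$ and $\chi_2\in\calB$. As $E$ is unitary on $\bbR$, $\chi$ is inner. If an inner function $\omega\in\calB$ divides both entries of $\chi$, then the entries of $\psi=e^{ip}E^{-1}\chi$ are in $\omega\Hloc$. By \eqref{d1} and the primitivity of $\psi$, $\omega$ is constant.

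Lemma~\ref{lma.c4} now gives $\wt\psi=e^{-ip}E\psi$. In the same way, $\wt\varphi=e^{ip}E\varphi$. By Lemma~\ref{lma.d3}, $\wt q=\Phi(p)q$. \qed

\subsection{Proof of Theorem~\ref{thm.a3}(iii) and (iv)}
Let $q(t)$ be a solution which is $C^1$ in $t$ with values in the Schwartz class. The systems \eqref{a1} and \eqref{a7} have a joint fundamental matrix $Z(t,x,z)$ with $Z(0,0,z)=I$. The matrix $E_t=Z(t,0,\cdot)$ is entire, with values in $SU(2)$ on $\bbR$.

Let $\psi$ be the column of $q(0)$ and $w=Z\psi$. Then $e^{-izx}w(0,x,z)\to e_2$ as $x\to+\infty$. In this limit $V\to0$ locally uniformly in $t$, and so \eqref{a7} gives $e^{-izx}w(t,x,z)\to e^{itP}e_2$. Thus the corresponding column of $q(t)$ is $e^{-itP}E_t\psi$. Similarly, the other column is $e^{itP}E_t\varphi$. Lemma~\ref{lma.d3} yields (iii).

The flow of \eqref{a8} is continuous on $L^2(\bbR)$ and preserves the Schwartz class \cite{Tsutsumi,Cazenave}. So (iv) follows from (ii) and (iii) by density. \qed

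\section{Proof of Theorem~\ref{thm.a4}}\label{sec.e}

\subsection{Preliminaries}
Let $\varphi,\psi,a,\theta,\sigma$ refer to $q(0)$, and let $\varphi^{(n)},\psi^{(n)}$ refer to $q(t_n,\cdot+x_n)$. A star marks the objects associated with $q_*$. Translation by $x_0$ satisfies \eqref{d3} with $p=x_0z$ and $E=W(x_0,\cdot)$. Therefore
$$
q(t_n,\cdot+x_n)=\Phi(p_n)q(0),\qquad p_n(z)=2t_nz^2+x_nz .
$$
Let $E_n$ be the corresponding matrices. We treat the case $t_n\to+\infty$; for $t_n\to-\infty$ the two half-planes below exchange their roles. After passing to a subsequence,
$$
\xi_n:=-x_n/(4t_n)\to\xi\in[-\infty,\infty],
$$
and, by Montel's theorem and Lemma~\ref{lma.c4},
\begin{equation}
\varphi^{(n)}\to\omega_-\varphi_*,\qquad \psi^{(n)}\to\omega_+\psi_*,\qquad a=\omega_-\omega_+a_*,
\label{e1}
\end{equation}
with $\omega_\pm$ in the unit ball of $H^\infty$. In particular, every zero of $a_*$ is a zero of $a$.

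\subsection{Away from the line $\Re z=\xi$}
We have $\Im p_n(z)=4t_n(\Re z-\xi_n)\Im z$. Put
$$
L_n=e^{ip_n}E_n=(\varphi^{(n)},\ e^{2ip_n}\psi^{(n)})\,(\varphi,\psi)^{-1}.
$$
Fix a real $\xi'>\xi$. For large $n$ we have $\norm{aL_n}\leq2$ in $\bbC_+\cap\{\Re z>\xi'\}$, while $\norm{L_n}=1$ on $\bbR$. By Lemma~\ref{lma.d1}, the functions $L_n$ are uniformly bounded in $\bbC_+$ near every point $z_0\in\overline{\bbC_+}$ with $\Re z_0>\xi$. If $z_0$ is real, the two constants theorem in a half-disk gives $\norm{L_n(z)}\leq1+o(1)$ as $z\to z_0$, uniformly for large $n$.

On the other hand, let $z\in\bbC_+$, $\Re z>\xi$ and $a(z)\neq0$. Then $e^{2ip_n(z)}\to0$, and by \eqref{e1}
$$
L_n(z)h\to\frac{\omega_-\det(h,\psi)}{a}\,\varphi_*,\qquad
\lim_{n\to\infty}\norm{L_n(z)}=\frac{\abs{\varphi_*}\abs{\psi}}{\abs{\omega_+a_*}}
\geq\frac{\abs{\varphi_*}\abs{\psi}}{\abs{a_*}} .
$$
Hence the last quotient is bounded near every $z_0$ as above, and its boundary values on $(\xi,\infty)$ are at most $1$. It follows that $a_*$ has no zeros with $\Re z>\xi$, and $\abs{a_*}=1$ a.e. on $(\xi,\infty)$.

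Let $\omega$ be the singular inner function defined by the restriction of $\sigma_*$ to a compact interval in $(\xi,\infty)$. Then $\abs{\varphi_*}\abs{\psi}/\abs{\omega}$ is bounded near this interval, and hence in all of $\bbC_+$. So $\omega$ divides every product of an entry of $\varphi_*$ and an entry of $\psi$. By Lemma~\ref{lma.b1}(i), $\omega$ is constant.

The same argument applies to $e^{-ip_n}E_n$ in $\Re z<\xi$. Thus $a_*=1$ if $\xi$ is infinite. Otherwise,
$$
a_*(z)=B(z)\exp\bigl(-i\tau_*/(z-\xi)\bigr),
$$
where $B$ is a Blaschke product with zeros on $\Re z=\xi$, and $0\leq\tau_*\leq\tau:=\sigma(\{\xi\})$.

\subsection{On the line $\Re z=\xi$}
It remains to prove that $\tau_*=0$ and that the zeros of $B$ are simple. By Lemma~\ref{lma.b1}, we can choose a row $\ell=(1,c)$ such that
$$
u=\ell\varphi,\quad v=\ell\psi,\quad u_*=\ell\varphi_*,\quad v_*=\ell\psi_*
$$
are all coprime to $\theta$. The functions $f_n=v\,\ell\varphi^{(n)}$ and $g_n=u\,\ell\psi^{(n)}$ are uniformly bounded in $\bbC_+$. By \eqref{e1},
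$$
f_ng_n\to h:=uvu_*v_*\,a/a_* .
$$
By \eqref{d3} and \eqref{b1}, the function
$$
k_n:=f_n-e^{2ip_n}g_n=e^{ip_n}\,\ell E_n(v\varphi-u\psi)
$$
is the product of $a$ and an entire function.

Pass to the variable $s=i/(z-\xi)$, which ranges over $\Re s>0$, and let a prime denote $d/ds$. The exponential $e^{2ip_n}$ can be eliminated by differentiation:
\begin{equation}
R_n:=f_n'g_n-f_ng_n'-2ip_n'f_ng_n=k_n'g_n-k_n(g_n'+2ip_n'g_n).
\label{e2}
\end{equation}
We have $p_n'/t_n=4s^{-3}-4i(\xi-\xi_n)s^{-2}$. So the first expression and Cauchy's estimates give
\begin{equation}
\sup_{\Re s\geq2}\abs{R_n}\leq Ct_n,\qquad
R_n/t_n\to-8is^{-3}h\quad\text{locally uniformly in }\Re s>0.
\label{e3}
\end{equation}

The half-plane $\Re s>1$ corresponds to a bounded set of $z$, and $e^{-\tau s}$ divides $a$. So $e^{\tau s}k_n$ is bounded there for each $n$. By the second expression in \eqref{e2}, $e^{\tau s}R_n$ is bounded in $\Re s\geq2$. The maximum principle and \eqref{e3} give $\abs{e^{\tau s}R_n}\leq Ce^{2\tau}t_n$ there. In the limit,
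$$
\abs{h}\leq C'\abs{s}^3e^{-\tau\Re s},\qquad \Re s\geq2 .
$$
For a non-zero bounded holomorphic function $h$ in $\Re s>0$, the largest $\tau'$ such that $e^{-\tau's}$ divides $h$ is $-\limsup_{s\to+\infty}s^{-1}\log\abs{h(s)}$. So $\tau'\geq\tau$ in our case. But if $\tau>0$, the functions $u,v,u_*,v_*$ have no such factor, and so $\tau'=\tau-\tau_*$. Hence $\tau_*=0$.

Finally, let $a$ have a zero of order $d$ at some point. By the second expression in \eqref{e2}, $R_n$ vanishes there to order at least $d-1$. By \eqref{e3} so does $h$, and hence so does $a/a_*$. Thus $a_*$ has at most a simple zero at this point. This proves part (i).

\subsection{Every eigenvalue occurs}
Let $a(\lambda)=0$. The system \eqref{a1} with the potential $q(t_n)$ and $z=\lambda$ has a non-zero solution which decays at both ends. Normalise it so that its maximal length is $1$, and let $x_n$ be a point where the maximum is attained. Along a subsequence, its values at $x_n$ converge, and $q(t_n,\cdot+x_n)$ converges weakly to some $q_*$. By the first claim of Lemma~\ref{lma.c4}, the system with the potential $q_*$ and $z=\lambda$ has a non-zero bounded solution. By Section~\ref{sec.c2}, this solution is a multiple of both Jost solutions. So $a_*(\lambda)=0$. \qed

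\appendix

\section{The $SU(2)$ nonlinear Fourier transform on $\ell^2(\bbZ)$}

Here Hardy classes and primitive columns refer to the unit disk. The transform $(A,B)$ of a finitely supported sequence $F$ is defined on the unit circle by
$$
\begin{pmatrix}\overline A&B\\-\overline B&A\end{pmatrix}
=\prod_{n}\frac1{\sqrt{1+\abs{F_n}^2}}
\begin{pmatrix}1&F_nz^n\\-\overline{F_n}z^{-n}&1\end{pmatrix},
$$
with $n$ increasing from left to right. By Tsai's theorem \cite{Tsai} (see also \cite{AMT}), it extends by continuity to a bijection from $\ell^2(\bbZ_{\geq0})$ onto the pairs $(A_+,B_+)$ such that $\psi=(B_+,A_+)^\top$ is primitive and $A_+(0)>0$. Likewise, it extends to a bijection from $\ell^2(\bbZ_{<0})$ onto the pairs $(A_-,B_-)$ such that $\varphi=(A_-,\overline{B_-})^\top$ is primitive and $\varphi(0)$ is a positive multiple of $e_1$. The transform of $F\in\ell^2(\bbZ)$ is defined by multiplying the two half-line matrices, which gives
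$$
A=\det(\varphi,\psi),\qquad \overline B=\jap{\varphi,\psi}.
$$

\begin{theorem}
The image of $\ell^2(\bbZ)$ is the set of all $(A,B)\in H^\infty\times L^\infty$ with $\abs{A}^2+\abs{B}^2=1$ a.e. and $A(0)>0$. If $\theta$ is the inner factor of $A$, then \eqref{a3} defines a bijection between the preimage of $(A,B)$ and $G(\theta)$.
\end{theorem}
\begin{proof}
Every transform has the stated properties, since $A(0)=A_-(0)A_+(0)$. Lemma~\ref{lma.b1} and Theorem~\ref{thm.b2} are conformally invariant. The lemma assigns an element $\gamma\in G(\theta)$ to every preimage. Conversely, given $\gamma$, apply the theorem with $a=A$ and $b=\overline B$. As $A(0)\neq0$, we have $\varphi(0)\neq0$, so exactly one $C\in SU(2)$ makes $C\varphi(0)$ a positive multiple of $e_1$. With this normalisation, $\psi_2(0)=A(0)/\varphi_1(0)>0$. By Tsai's theorem, the two columns come from exactly one $F\in\ell^2(\bbZ)$.
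\end{proof}

\end{document}
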